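\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amscd,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{set}[thm]{Setting}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\qp{\mathbb Q_p}\def\zp{\mathbb Z_p}\def\fp{\mathbb F_p}
\def\hqp{\widehat{\mathbb Q}_p}\def\bB{\mathbb B}\def\cV{\mathscr V}
\def\crys{{\sf crys}}\def\rig{{\sf rig}}\def\dR{{\sf dR}}\def\syn{{\sf syn}}
\def\et{{\sf \acute et}}\def\an{{\sf an}}\def\reg{{\sf reg}}\def\ch{{\sf ch}}
\def\Fil{{\sf Fil}}\def\gr{{\sf gr}}\def\Spec{{\sf Spec}}\def\Spa{{\sf Spa}}
\def\RG{R\varGamma}\def\ol{\overline}\def\lra{\longrightarrow}

\begin{document}
\title[Regular models and $p$-adic regulators]{Syntomic cohomology of regular
models and the image of $p$-adic regulators}
\author{Claude}
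\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in weight at most $-2$ the syntomic cohomology of a regular
projective scheme over a $p$-adic integer ring maps exactly onto the exponential
part of Galois cohomology. It follows that for every proper smooth variety over a
number field, every $m>0$ and every prime $p$, the $p$-adic regulator sends the
integral part of $K_m$ into the finite part of Bloch--Kato. Neither the
monodromy-weight conjecture nor a bound on the twist is assumed.
\end{abstract}
\maketitle

\section{\bf Introduction}

Let $p$ be a prime number, let $K$ be a finite extension of $\qp$, and let $X$ be
a regular scheme, projective and flat over $O_K$. The syntomic cohomology
$H^*_\syn(X,r)$ of \cite{BMS}, \cite{BL} maps to $H^*(X_K,\qp(r))$. For
semistable $X$ it is, by \cite{BM}, the cohomology of Sato's $p$-adic \'etale
Tate twists \cite{S1}. Put $\cV^i:=H^i(X_{\ol K},\qp)$. Those classes in
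$H^{i+1}_\syn(X,r)$ which vanish on $X_{\ol K}$ give, through the
Hochschild--Serre spectral sequence, a subspace
\[ \varPhi^{i,r}\subset H^1(K,\cV^i(r)). \]

Our first aim is to locate $\varPhi^{i,r}$ among the subspaces
$H^1_e\subset H^1_f\subset H^1_g$ of Bloch and Kato \cite{BK}. For strict
semistable $X$, Sato proved that $\varPhi^{i,r}\subset H^1_f$ when
$0\le r\le p-2$ and the $p$-adic monodromy-weight conjecture holds in degree $i$,
with equality if also $r\ge\dim(X_K)-p+3$ (\cite{S2} Theorem 9.1). We obtain an
unconditional answer whenever $2r\ne i+1$.

\begin{thm}[{\bf\S\ref{sect5}}]\label{thmA}
Let $i,r\ge0$.
\begin{enumerate}
\item If $2r>i+1$, then $\varPhi^{i,r}=H^1_e(K,\cV^i(r))$.
\item Suppose that $X$ has strict semistable reduction. If $2r<i+1$, then
$\varPhi^{i,r}=H^1_g(K,\cV^i(r))$. If $2r=i+1$, then
$H^1_e\subset\varPhi^{i,r}\subset H^1_g$.
\end{enumerate}
\end{thm}

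Our second aim, and the main one, concerns regulators. Now let $K$ be a number
field and $V$ a proper smooth variety over $K$. For $2r>i+1\ge1$ the \'etale Chern
character defines
\[ \reg_p:K_{2r-i-1}(V)_{\mathfrak o}\lra H^1(K,H^i(\ol V,\qp(r))), \]
where the source is the integral part of Scholl \cite{Sc1}. According to the
conjecture of Bloch and Kato, the image lies in $H^1_f$ and spans it. We prove the
containment in a stronger form.

\begin{thm}[{\bf\S\ref{sect6}}]\label{thmB}
Let $p$ be any prime, let $2r>i+1\ge1$, and let
$x\in K_{2r-i-1}(V)_{\mathfrak o}$. The restriction of $\reg_p(x)$ to a finite
place $v$ is zero if $v\nmid p$, and belongs to
$H^1_e(K_v,H^i(\ol V,\qp(r)))$ if $v\mid p$. In particular
\[ {\sf Im}(\reg_p)\subset H^1_f(K,H^i(\ol V,\qp(r))). \]
\end{thm}

The containment in $H^1_f$ is due to Nizio\l\ \cite{Ni} for potentially good
reduction. For general reduction it is Sato's \cite{S2} Theorem 1.1, under two
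hypotheses: $r\le p-2$, and the monodromy-weight conjecture. Theorem \ref{thmB}
removes both. The general unconditional result known before is that of
Nekov\'a\v r and Nizio\l\ (\cite{NN} Theorem B), which puts the regulators of all
homologically trivial classes, integral or not, in the larger group $H^1_g$.
Results for large twists are in \cite{CN} and \cite{S3}. The assertion at
$v\nmid p$ is a well-known consequence of Deligne's theorem on weights (cf.\
\cite{Sc2} \S2).

Our proof transports that weight argument to $v\mid p$. Sato detects a class by
its boundary in the \emph{homology} of the special fiber, and needs the
monodromy-weight conjecture to know that nothing is lost. We instead factor the
obstruction through the rigid \emph{cohomology} of the special fiber, whose
weights are bounded above however singular the fiber is. The main tools are the
Beilinson fiber square of \cite{AMMN} and Scholze's primitive comparison theorem
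\cite{Sz}. A description of $p$-adic Tate twists of regular schemes by rigid and
de Rham cohomology was proposed by Flach and Morin \cite{FMo}, and a
specialization map from rigid cohomology to $D_\crys$ was constructed by Wu
\cite{Wu}. Compatibilities of syntomic boundary maps with the Bloch--Kato
exponential, akin to Theorem \ref{thm5}, appear in \cite{NN} Proposition 1.1 and
in \cite{FKM}.

Two parts of the Bloch--Kato conjecture are not settled here. We say nothing about
spanning. For $K_0$, that is for $2r=i+1$, the containment is known under the
monodromy-weight conjecture (\cite{Ne} Theorem 3.1), and we prove it only for
classes having an extension which is homologically trivial on the components of
the special fiber (Proposition \ref{prop6}).

The plan is as follows. Section \ref{sect2} collects the facts on syntomic
complexes that we use. In \S\ref{sect3} we compute Frobenius eigenspaces of the
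crystalline cohomology of singular schemes, and in \S\ref{sect4} we construct and
study period maps. Theorems \ref{thmA} and \ref{thmB} are proved in
\S\ref{sect5} and \S\ref{sect6}.

\section*{\bf Notation}

For a complex $M$ with an endomorphism $\varphi$, we write $[M]^{\varphi=p^r}$ for
the mapping fiber of $\varphi-p^r$. An algebraic number has weight $w$ if all its
complex absolute values equal $p^{w/2}$. Galois cohomology and $p$-adic \'etale
cohomology are continuous.

For a finite extension $K/\qp$ we let $C$ be the completion of $\ol K$, and
$t\in B^+_\crys$ the period of a generator of $\zp(1)$. For a $p$-adic
representation $W$ of $G_K$, the groups $H^1_e$, $H^1_f$, $H^1_g$ are the kernels
of $H^1(K,W)\to H^1(K,W\otimes B)$ for $B=B_\crys^{\varphi=1}$, $B_\crys$,
$B_\dR$, respectively.

\section{\bf Syntomic complexes}\label{sect2}

For a scheme $T$ and $r\ge0$, let $\zp(r)(T)$ be the syntomic complex of
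\cite{BL} \S8. Put $\qp(r)(T):=\zp(r)(T)[p^{-1}]$, with cohomology groups
$H^j_\syn(T,r)$. For a $p$-complete ring $A$, let $L\Omega_A$ be the
$p$-completed derived de Rham complex over $\zp$, with Hodge filtration
$F^\bullet$. We use the following results.

\smallskip\noindent
{\bf(S1)} (\cite{BL} \S\S8--9.) The complexes $\zp(r)$ satisfy Zariski descent
and carry products and universal Chern classes. The complex $\zp(1)(T)$ is the
$p$-completion of $\RG(T,\mathbb G_m)[-1]$. There is a natural map
\[ \gamma:\zp(r)(T)\lra\RG_\et(T[p^{-1}],\zp(r)) \]
which respects products and Chern classes. Hence Gillet's construction \cite{Gi}
gives Chern characters $\ch_r:K_m(T)\to H^{2r-m}_\syn(T,r)$ lifting the \'etale
ones (compare \cite{S2} \S5).

\smallskip\noindent
{\bf(S2)} (\cite{BM} Example 1.4, Theorem 1.8.) The restriction of the \'etale
complex $\mathbb Z/p^n(r)_T$ to $T\otimes\fp$ is the syntomic complex of the
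formal completion $\widehat T$. If $T$ is regular and semistable over a $p$-adic
integer ring, then $\mathbb Z/p^n(r)_T$ is isomorphic to Sato's complex
$\mathfrak T_n(r)_T$, compatibly with the restriction to the generic fiber.

\smallskip\noindent
{\bf(S3)} (\cite{AMMN} Theorem F(1).) Let $A$ be a $p$-complete, $p$-torsion free
quasisyntomic ring. Then $L\Omega_A\simeq\RG_\crys((A/p)/\zp)$ (\cite{Bh}
Theorem 3.27), and naturally in $A$
\[ \qp(r)(A)\simeq{\sf fib}\big(\varphi-p^r:F^rL\Omega_A\to L\Omega_A\big)[p^{-1}]. \]
Thus there is a natural distinguished triangle, whose second arrow is the
canonical one,
\begin{equation}\label{eq:loc}
\qp(r)(A)\overset{\alpha}\lra\big[L\Omega_A[p^{-1}]\big]^{\varphi=p^r}
\lra(L\Omega_A/F^r)[p^{-1}].
\end{equation}
By its construction from \cite{AMMN} Theorem 6.17, $\alpha$ is the restriction to
$B=A/p$ followed by an isomorphism
$\qp(r)(B)\simeq[\RG_\crys(B/\zp)[p^{-1}]]^{\varphi=p^r}$ which is natural in the
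quasisyntomic $\fp$-algebra $B$. This last point is needed only for Proposition
\ref{prop6}.

\smallskip\noindent
{\bf(S4)} Let $S$ be a $p$-torsion free perfectoid ring. Then $S$ is
quasisyntomic, $L\Omega_S=A_\crys(S)$, and
$(L\Omega_S/F^r)[p^{-1}]=B^+_\dR(S)/\Fil^r$ as filtered rings (\cite{AMMN} \S7).
For $r\ge1$ there is a natural isomorphism
$\gamma':\zp(r)(S)\simeq\RG_\et(S[p^{-1}],\zp(r))$ (\cite{BS} Theorem 9.4). We
shall not need to know that $\gamma'=\gamma$.

\begin{set}\label{set}
Let $K$ be a finite extension of $\qp$, and let $X$ be a regular scheme,
projective and flat over $O_K$. Put $\cV^j:=H^j(X_{\ol K},\qp)$ and
$Z:=X\otimes_{\mathbb Z}\fp$. We regard $Z$ as a scheme over $\fp$, so that
Frobenius acts linearly on its cohomology.
\end{set}

For a projective local complete intersection $Z$ over $\fp$, put
\[ E_r(Z):=\big[\RG_\crys(Z/\zp)[p^{-1}]\big]^{\varphi=p^r}. \]

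\begin{prop}\label{prop2}
In Setting {\rm\ref{set}} and for $r\ge1$, the triangles \eqref{eq:loc} glue to a
distinguished triangle
\begin{equation}\label{eq:glob}
\qp(r)(X)\overset{\alpha}\lra E_r(Z)\lra\RG(X_K,\Omega^{<r})
\overset{\partial}\lra\qp(r)(X)[1].
\end{equation}
The $j$-th cohomology group of the third term is $H^j_\dR(X_K)/F^r$.
\end{prop}

\begin{proof}
Being regular and flat, $X$ is a flat local complete intersection over $\zp$. So
$Z$ is a local complete intersection over $\fp$, and (S3) applies to the affine
open subsets of $\widehat X$. By (S2) and proper base change,
$\zp(r)(X)\simeq\zp(r)(\widehat X)$. This identifies the first two terms.

The graded pieces of $L\Omega/F^r$ are the completions of the perfect complexes
$\wedge^aL_{X/\zp}[-a]$, $0\le a<r$. Their cohomology on $X$ is finitely generated
over $\zp$, so the completion may be omitted. After inverting $p$ we then get the
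truncated de Rham complex of $X_K$ over $\qp$, which is also the one over $K$. The
last assertion follows from the degeneration of the Hodge spectral sequence.
\end{proof}

\section{\bf Frobenius eigenspaces of crystalline cohomology}\label{sect3}

In this section $Z$ is any projective local complete intersection over $\fp$. Its
crystalline cohomology need not be finitely generated. The following form of
Dwork's trick shows that the Frobenius eigenspaces are nevertheless small.

\begin{prop}\label{prop3}
The natural map $\RG_\rig(Z/\qp)\to\RG_\crys(Z/\zp)[p^{-1}]$ induces an
isomorphism $[\RG_\rig(Z/\qp)]^{\varphi=p^r}\simeq E_r(Z)$.
\end{prop}

\begin{proof}
Embed $Z$ in the formal projective space $P$ over $\zp$, and let $\sigma$ be the
Frobenius lift which raises the coordinates to the $p$-th power. Let
${\sf Spf}(A)$ be an intersection of standard affine open subsets, and let
$I=(f_1,\dots,f_m)\subset A$ be the ideal of $Z$.

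Let $D$ be the $p$-completed PD-envelope of $I$, compatible with the divided
powers of $(p)$. It is $p$-torsion free, since $I$ is locally generated by $p$ and
a sequence that is regular modulo $p$ (\cite{Bh} Lemma 3.38). For $n\ge0$ let
\[ B_n:=A[p^{-1}]\langle u_1,\dots,u_m\rangle/(pu_k-f_k^{p^n})_k \]
be the affinoid algebra of the closed tube $\{|f|\le|p|^{1/p^n}\ (f\in I)\}$. The
ring $A[p^{-1}]$ has dense image in the Banach algebras $B_n$ and $D[p^{-1}]$. We
have four continuous homomorphisms.
\begin{itemize}
\item The restriction $\rho:B_{n+1}\to B_n$.
\item The map $s:B_n\to B_{n+1}$ extending $\sigma^*$. It exists because
$\sigma^*f\equiv f^p \bmod p$, so that $|\sigma^*f|\le\max(|f|^p,|p|)$.
\item The $A$-linear map $a:B_1\to D[p^{-1}]$ with $a(u_k)=(p-1)!\,f_k^{[p]}$.
\item The $A$-linear map $b:D[p^{-1}]\to B_0$. It exists because $I$ maps into the
PD-ideal $pB_0^\circ$ of the ring of power-bounded elements.
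\end{itemize}
Write $\varphi$ for the continuous extension of $\sigma^*$ to $B_n$ (namely
$\rho s$) and to $D[p^{-1}]$. By density, all these maps commute with $\varphi$,
extend to the de Rham complexes, are compatible with shrinking ${\sf Spf}(A)$, and
satisfy
\begin{equation}\label{eq:dwork}
\rho s=\varphi,\qquad s\rho=\varphi,\qquad a(sb)=\varphi,\qquad (sb)a=\varphi.
\end{equation}

Let $M_n$ and $M_\crys$ be the \v Cech--de Rham complexes of $B_n$ and
$D[p^{-1}]$ for the standard covering. Then $M_\crys$ computes
$\RG_\crys(Z/\zp)[p^{-1}]$ (\cite{BO} \S7). Since $Z$ is proper and the closed
tubes form an admissible covering of the open tube, $R\varprojlim_\rho M_n$
computes $\RG_\rig(Z/\qp)$. The natural map of the statement is the one induced by
$a$. It is Berthelot's map (\cite{Be} 1.9), and is functorial in $Z$.

On any mapping fiber $[M]^{\varphi=p^r}$ the endomorphism $\varphi$ is homotopic
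to $p^r$, hence is a quasi-isomorphism. By \eqref{eq:dwork}, $\rho$ and $a$
therefore induce quasi-isomorphisms
\[ \cdots\to[M_2]^{\varphi=p^r}\to[M_1]^{\varphi=p^r}\to[M_\crys]^{\varphi=p^r}. \]
Taking the derived limit proves the proposition.
\end{proof}

\begin{cor}\label{cor3}
\begin{enumerate}
\item $H^j(E_r(Z))=0$ for $j<2r$.
\item If $Z_0\to Z$ is surjective and $Z_0$ is smooth and projective over $\fp$,
then $H^{2r}(E_r(Z))\to H^{2r}_\crys(Z_0/\zp)[p^{-1}]$ is injective.
\end{enumerate}
\end{cor}

\begin{proof}
By \cite{dJ}, a covering $Z_0\to Z$ as in (2) exists, and any such covering
extends to a proper hypercovering $Z_\bullet\to Z$ with smooth projective terms.
Proper descent for rigid cohomology \cite{Tz} gives a Frobenius-equivariant
spectral sequence
\[ E_1^{a,b}=H^b_\crys(Z_a/\zp)[p^{-1}]\Longrightarrow H^{a+b}_\rig(Z/\qp), \]
and $E_1^{a,b}$ is finite-dimensional and pure of weight $b$ by \cite{KM}. Hence
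$H^j_\rig:=H^j_\rig(Z/\qp)$ is finite-dimensional with weights $\le j$, and the
kernel of its restriction to $Z_0$ has weights $\le j-1$. Proposition \ref{prop3}
gives exact sequences
\[ 0\to H^{j-1}_\rig/(\varphi-p^r)\to H^j(E_r(Z))\to(H^j_\rig)^{\varphi=p^r}\to0. \]
Both assertions follow, because $p^r$ has weight $2r$.
\end{proof}

\section{\bf Period maps}\label{sect4}

We return to Setting \ref{set} and assume $r\ge1$. Our purpose is to map
\eqref{eq:glob} to the fundamental exact sequence on the pro-\'etale site.

Consider perfectoid Huber pairs $(R,R^+)$ which admit a morphism from $(C,O_C)$.
Put
\[ \varLambda_r(R):=H^0_\et(\Spec(R),\qp(r)),\qquad
B_r(R^+):=A_\crys(R^+)[p^{-1}]^{\varphi=p^r}. \]
By (S3) and (S4), $H^0_\syn(R^+,r)$ is the kernel of
$B_r(R^+)\to B^+_\dR(R^+)/\Fil^r$. The identity
$H^0_\et(\Spec(R),\zp)=A_{\sf inf}(R^+)^{\varphi=1}$ and the inclusion
$\qp(r)\simeq\qp t^r\subset B^+_\crys$ thus define a natural map
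\[ \iota:\varLambda_r(R)\lra H^0_\syn(R^+,r). \]

\begin{lem}\label{lem4a}
The map $\iota$ is bijective, and $\gamma\circ\iota$ is multiplication by a
constant $\lambda_r\in\qp^\times$ which does not depend on $(R,R^+)$.
\end{lem}

\begin{proof}
Let $e$ be a natural $\qp$-linear endomorphism of $\varLambda_r$. It acts on the
line $\varLambda_r(C)$ by a scalar. By naturality it acts by the same scalar on
$\varLambda_r(C')$ for every complete algebraically closed extension $C'$ of $C$.
An element of $\varLambda_r(R)$ is a continuous function on $\pi_0(\Spec(R))$, and
is determined by its pull-backs along all maps $(R,R^+)\to(C',O_{C'})$. So $e$ is
this scalar for every $(R,R^+)$.

Take $e=\gamma'\circ\iota$. The scalar is non-zero, as $t^r\ne0$ and $\gamma'$ is
bijective. Hence $\iota$ is bijective. Now take $e=\gamma\circ\iota$. By (S1), a
generator of $T_p(O_C^\times)=H^0(\zp(1)(O_C))$ has an $r$-th power which $\gamma$
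sends to a generator of $\zp(r)$. So this scalar is non-zero as well.
\end{proof}

Let $X^\an$ be the adic space of $X_K$, with its pro-\'etale site \cite{Sz}. It is
also the generic fiber of $\widehat X$. The site has a basis $\mathscr B$
consisting of the affinoid perfectoid objects $U$, with completion $\Spa(R,R^+)$,
such that $R$ contains $\ol K$ and $U$ lies over the generic fiber of an affine
open subset of $\widehat X$. Each $U\in\mathscr B$ determines a morphism
$\Spec(R^+)\to X$, functorially in $U$.

We sheafify the triangles \eqref{eq:loc} for $A=R^+$ on $\mathscr B$. By (S4), the
first term is $U\mapsto\RG(U,\hqp(r))$, so its sheafification is concentrated in
degree $0$. The third term gives the sheaf $\bB^+_\dR/\Fil^r$. So the second term
is also concentrated in degree $0$, where it is the sheaf $\bB_r$ associated with
$U\mapsto B_r(R^+)$. By Lemma \ref{lem4a} we obtain an exact sequence of
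$\hqp$-modules
\begin{equation}\label{eq:fund}
0\lra\hqp(r)\overset{\iota}\lra\bB_r\lra\bB^+_\dR/\Fil^r\lra0.
\end{equation}

Pull-back along the morphisms $\Spec(R^+)\to X$ now yields a morphism of
distinguished triangles
\begin{equation}\label{eq:period}
\begin{CD}
\qp(r)(X)@>{\alpha}>>E_r(Z)@>>>\RG(X_K,\Omega^{<r})\\
@V{\lambda_r^{-1}\gamma}VV@VVV@VV{\theta}V\\
\RG(X^\an,\hqp(r))@>>>\RG(X^\an,\bB_r)@>>>\RG(X^\an,\bB^+_\dR/\Fil^r).
\end{CD}
\end{equation}
Here we identify $\RG(X^\an,\hqp(r))$ with $\RG_\et(X_K,\qp(r))$. The left arrow
is $\lambda_r^{-1}\gamma$ by Lemma \ref{lem4a} and the naturality of $\gamma$. The
arrow $\theta$ is given by the functoriality of $L\Omega/F^r$.

Let $\pi:X^\an\to\Spa(K)$ be the structure map, and put $P:=R\pi_*\hqp$. The
pro-\'etale site of $\Spa(K)$ consists of the profinite $G_K$-sets and computes
continuous Galois cohomology (\cite{Sz} Proposition 3.7). The cohomology sheaves
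of $P$ are the $\cV^j$, and on $\Spa(K)$ the sequence \eqref{eq:fund} is
\begin{equation}\label{eq:fundK}
0\lra\qp(r)\lra(B^+_\crys)^{\varphi=p^r}\lra B^+_\dR/t^r\lra0.
\end{equation}
Cup product maps $P\otimes\eqref{eq:fundK}$ to $R\pi_*\eqref{eq:fund}$. This is an
isomorphism of triangles. Indeed, this is clear on the first term. On the third
term it follows from the primitive comparison theorem
$P\otimes\bB^+_\dR\simeq R\pi_*\bB^+_\dR$ (\cite{Sz} Theorem 8.8(i)).

In particular, a class $y\in H^i(X^\an,\bB^+_\dR/\Fil^r)$ has a geometric
restriction $\ol y\in(\cV^i\otimes B^+_\dR/t^r)^{G_K}$. Let
$F^1H^{i+1}(X_K,\qp(r))$ be the kernel of the restriction to $X_{\ol K}$, and let
\[ \epsilon:F^1H^{i+1}(X_K,\qp(r))\lra H^1(K,\cV^i(r)) \]
be the edge map. Write $\delta_X$ and $\delta_K$ for the connecting maps of
\eqref{eq:fund} and of $\cV^i\otimes\eqref{eq:fundK}$.

\begin{lem}\label{lem4b}
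For $y$ as above, $\delta_X(y)\in F^1$ and
$\epsilon(\delta_X(y))=\pm\delta_K(\ol y)$.
\end{lem}

\begin{proof}
The class $y$ lifts to $H^i(K,\tau_{\le i}P\otimes B^+_\dR/t^r)$. On the other hand
$F^1=H^{i+1}(K,\tau_{\le i}P(r))$, and $\epsilon$ is induced by
$\tau_{\le i}P\to\cV^i[-i]$. So the lemma is the naturality of the connecting map
of $(-)\otimes\eqref{eq:fundK}$ for the morphisms
$P\leftarrow\tau_{\le i}P\to\cV^i[-i]$.
\end{proof}

The next proof adapts the Poincar\'e duality argument of Fontaine and Messing
\cite{FM}. It spares us a comparison of $\theta$ with other period maps.

\begin{prop}\label{prop4}
The map $y\mapsto\ol{\theta(y)}$ is a bijection
\[ \ol\theta:H^i_\dR(X_K)/F^r\lra(\cV^i\otimes B^+_\dR/t^r)^{G_K}. \]
\end{prop}

\begin{proof}
We may assume that $X$ is connected. Then so is $X_K$; let $d$ be its dimension.
The maps $\theta$, for all $r$, respect the Hodge filtrations. On graded pieces
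they give a ring homomorphism
\[ \theta_\gr:\bigoplus_{a,b}H^b(X_K,\Omega^a)\lra
\bigoplus_{a,b}\cV^{a+b}\otimes C(a). \]

Let $L$ be an ample line bundle on $X$. Let $h\in H^1(X_K,\Omega^1)$ be the image
of $c_1(L)\in H^2_\syn(X,1)$ under the natural map
$\qp(1)\to F^1L\Omega[p^{-1}]\to\gr^1L\Omega[p^{-1}]$ given by (S3). On
$\mathscr B$, the composite of $\iota$ with this map is the inclusion
$\hqp t\subset\gr^1\bB^+_\dR$. Hence by Lemma \ref{lem4a}
\[ \theta_\gr(h)=\lambda_1^{-1}c_1^\et(L)\in\cV^2(1)\subset\cV^2\otimes C(1). \]
As $L$ is ample, $\theta_\gr(h^d)\ne0$. Thus $h^d$ is a basis of
$H^d(X_K,\Omega^d)$ over the field $H^0(X_K,\mathscr O)$. By Serre duality, every
non-zero element of $H^b(X_K,\Omega^a)$ divides $h^d$. So $\theta_\gr$ is
injective on each $H^b(X_K,\Omega^a)$.

The source of $\ol\theta$ has graded pieces $H^{i-a}(X_K,\Omega^a)$ and
$\cV^i\otimes B^+_\dR/t^r$ has graded pieces $\cV^i\otimes C(a)$, for $0\le a<r$.
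It follows that $\ol\theta$ is injective. By the Hodge--Tate decomposition, the
dimension of its target over $K$ is at most
\[ \sum_{0\le a<r}\dim_K(\cV^i\otimes C(a))^{G_K}
=\sum_{0\le a<r}\dim_KH^{i-a}(X_K,\Omega^a), \]
which is the dimension of its source. So $\ol\theta$ is bijective.
\end{proof}

\section{\bf Comparison with the exponential part of Bloch--Kato}\label{sect5}

We keep Setting \ref{set}. By definition
$\varPhi^{i,r}=\epsilon\big(F^1\cap\gamma(H^{i+1}_\syn(X,r))\big)$. The following
theorem contains Theorem \ref{thmA}(1).

\begin{thm}\label{thm5}
Let $i\ge0$ and $r\ge1$, and let $U^{i,r}$ be the kernel of
$\alpha:H^{i+1}_\syn(X,r)\to H^{i+1}(E_r(Z))$.
\begin{enumerate}
\item We have $\gamma(U^{i,r})\subset F^1$ and
$\epsilon\gamma(U^{i,r})=H^1_e(K,\cV^i(r))$. In particular
$H^1_e(K,\cV^i(r))\subset\varPhi^{i,r}$.
\item If $2r>i+1$, then $\partial:H^i_\dR(X_K)/F^r\to H^{i+1}_\syn(X,r)$ is
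bijective, $U^{i,r}=H^{i+1}_\syn(X,r)$, and $\varPhi^{i,r}=H^1_e(K,\cV^i(r))$.
\end{enumerate}
\end{thm}

\begin{proof}
By \eqref{eq:glob}, $U^{i,r}$ is the image of $\partial$. By \eqref{eq:period} and
Lemma \ref{lem4b}, $\gamma\partial$ takes values in $F^1$ and
\[ \epsilon\gamma\partial=\pm\lambda_r\,\delta_K\,\ol\theta. \]
So Proposition \ref{prop4} gives $\epsilon\gamma(U^{i,r})={\sf Im}(\delta_K)$.

Put $W:=\cV^i(r)$. Division by $t^r$ maps $\cV^i\otimes\eqref{eq:fundK}$ to the
exact sequence (\cite{BK} Proposition 1.17)
\[ 0\lra W\lra W\otimes B_\crys^{\varphi=1}\lra W\otimes B_\dR/B^+_\dR\lra0. \]
This map is the identity on the first terms. On the third terms it is injective,
with cokernel $\cV^i\otimes B_\dR/B^+_\dR$. That cokernel has no non-zero
invariants, since $(\cV^i\otimes C(a))^{G_K}=0$ for $a<0$. Hence the two sequences
have connecting maps with the same image in $H^1(K,W)$, and for the second
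sequence this image is $H^1_e(K,W)$. This proves (1).

If $2r>i+1$, then $H^i(E_r(Z))=H^{i+1}(E_r(Z))=0$ by Corollary \ref{cor3}(1). So
(2) follows from \eqref{eq:glob} and (1).
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thmA}(2)}]
We may assume that $X_K$ has pure dimension $d$ and that $i\le2d$. Then
$0\le r\le d$. Put $(i',r'):=(2d-i,\,d+1-r)$, so that
$2r'-i'-1=i+1-2r\ge0$.

By Sato's arithmetic duality (\cite{S1} Corollary 10.6.1), the images of the
finite groups $H^{i+1}(X,\mathfrak T_n(r))$ and $H^{i'+1}(X,\mathfrak T_n(r'))$ in
the cohomology of $X_K$ are exact annihilators of each other. We use (S2) and pass
to the limit over $n$. The Hochschild--Serre spectral sequence degenerates with
$\qp$-coefficients, and its filtration is self-dual. Hence, as at the end of
\cite{S2} \S9, $\varPhi^{i,r}$ and $\varPhi^{i',r'}$ are exact annihilators under
the Tate pairing.

The annihilator of $H^1_e(K,\cV^{i'}(r'))$ is $H^1_g(K,\cV^i(r))$ (\cite{BK}
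Proposition 3.8). Theorem \ref{thm5} for $(i',r')$ thus gives
$\varPhi^{i,r}\subset H^1_g$, with equality if $2r<i+1$. If $2r=i+1$, then
$r\ge1$, and $H^1_e\subset\varPhi^{i,r}$ by Theorem \ref{thm5}(1).
\end{proof}

We can now say exactly how much of the monodromy-weight conjecture is needed for
the equality $\varPhi^{i,r}=H^1_f$.

\begin{cor}\label{cor5}
Let $X$ be strict semistable of relative dimension $d$, and let $r\ge0$.
\begin{enumerate}
\item If $2r>i+1$, then $\varPhi^{i,r}=H^1_f$ if and only if
$D_\crys(\cV^i(r))^{\varphi=1}=0$.
\item If $2r<i+1$, then $\varPhi^{i,r}=H^1_f$ if and only if
$D_\crys(\cV^{2d-i}(d+1-r))^{\varphi=1}=0$.
\item If the $p$-adic monodromy-weight conjecture holds for $X$ in degree $i$,
then $\varPhi^{i,r}=H^1_f$, with no condition relating $p$ and $r$.
\end{enumerate}
\end{cor}

\begin{proof}
For a de Rham representation $W$ we have
$H^1_f/H^1_e\simeq D_\crys(W)/(1-\varphi)$, and $H^1_g/H^1_f$ is dual to the
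corresponding quotient for $W^*(1)$ (\cite{BK} 3.8 and 3.8.4). This gives (1) and
(2).

By \cite{Tj}, $D_\crys(\cV^j)$ is the kernel of the monodromy on Hyodo--Kato
cohomology. Under the hypothesis of (3) it has weights $\le j$ for $j=i$, and by
Poincar\'e duality for $j=2d-i$. Hence $H^1_e=H^1_f$ if $2r\ge i+1$, and
$H^1_f=H^1_g$ if $2r\le i+1$. Now apply Theorem \ref{thmA}.
\end{proof}

\section{\bf Image of $\boldsymbol p$-adic regulators}\label{sect6}

Let $\ell$ be a prime, $K$ a finite extension of $\mathbb Q_\ell$, and $V$ a
proper smooth variety over $K$. By \cite{dJ} there is an alteration $f:V'\to V$
such that $V'$ is the generic fiber of a projective strict semistable scheme $X$
over the integer ring of a finite extension of $K$. The integral part
$K_m(V)_{O_K}$ consists of the $x\in K_m(V)\otimes\mathbb Q$ such that $f^*x$
comes from $K_m(X)\otimes\mathbb Q$. It does not depend on the choices (\cite{Sc1}
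\S1). Over a number field, a class is integral when it is integral over every
non-archimedean completion. Since regulators commute with extension of the base
field, Theorem \ref{thmB} follows from the next statement.

\begin{thm}\label{thm6}
Let $2r>i+1\ge1$ and $x\in K_{2r-i-1}(V)_{O_K}$. Then $\ch_r(x)$ vanishes in
$H^{i+1}(\ol V,\qp(r))$. The class $\reg_p(x)\in H^1(K,H^i(\ol V,\qp(r)))$ is zero
if $\ell\ne p$, and lies in $H^1_e$ if $\ell=p$.
\end{thm}

\begin{proof}
Regard $X$ as a regular projective flat scheme over $O_K$, and $V'$ as a smooth
$K$-scheme. The trace shows that $f^*:H^*(\ol V,\qp)\to H^*(V'_{\ol K},\qp)$ is a
split injection of $G_K$-modules. Since $H^1_e$ is an additive functor, we may
replace $V$ by $V'$ and assume that $x$ comes from
$\widetilde x\in K_{2r-i-1}(X)\otimes\mathbb Q$.

Suppose $\ell\ne p$, and let $Y$ be the special fiber of $X$. By \cite{De},
$H^j(\ol Y,\qp(r))$ has negative weights for $j=i,\,i+1$. Proper base change and
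the Hochschild--Serre spectral sequence give
$H^{i+1}(X,\qp(r))=H^{i+1}(Y,\qp(r))=0$. So $\ch_r(x)=0$.

Suppose $\ell=p$. By (S1), $\ch_r(x)=\gamma(\ch_r(\widetilde x))$ with
$\ch_r(\widetilde x)\in H^{i+1}_\syn(X,r)$. By Theorem \ref{thm5}, this class lies
in $F^1$, and $\reg_p(x)=\epsilon(\ch_r(x))$ lies in $H^1_e$.
\end{proof}

For $K_0$ the group $H^{2r}(E_r(Z))$ does not vanish, and the method gives the
following criterion. When $X$ is strict semistable, one may take for $Z_0$ the
disjoint union of the components of the special fiber.

\begin{prop}\label{prop6}
In Setting {\rm\ref{set}}, let $Z_0\to Z$ be surjective with $Z_0$ smooth and
projective over $\fp$. Let $r\ge1$, and let $z\in K_0(X)\otimes\qp$ be such that
the crystalline Chern character of $z|_{Z_0}$ vanishes in degree $2r$. Then
$\ch_r(z)$ vanishes on $X_{\ol K}$, and its $p$-adic Abel--Jacobi class lies in
$H^1_e(K,\cV^{2r-1}(r))$.
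\end{prop}

\begin{proof}
The canonical map $H^{2r}_\syn(Z_0,r)\to H^{2r}_\crys(Z_0/\zp)[p^{-1}]$ respects
Chern classes. It is injective, since $p^r$ is not an eigenvalue of $\varphi$ in
degree $2r-1$. So the syntomic class $\ch_r(z)$ restricts to zero on $Z_0$. By the
last part of (S3), $\alpha(\ch_r(z))$ also restricts to zero on $Z_0$. Then
$\alpha(\ch_r(z))=0$ by Corollary \ref{cor3}(2), and Theorem \ref{thm5}(1)
applies.
\end{proof}

One expects that every homologically trivial cycle on $X_K$ has an extension $z$
of this kind (cf.\ \cite{Bei} \S2). We have not proved this.

\begin{rem}
Scholl (\cite{Sc2} \S1) considers subspaces $H_{\mathcal M/\mathfrak o}$ and
$H_{\mathcal M,f}\subset H_{\mathcal M,nr}$ of the motivic cohomology
$H^j_{\mathcal M}(V,\mathbb Q(r))$, $j<2r$, over a number field. They are defined
by integrality, by the finite condition for all primes and all places, and by the
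finite condition at places prime to the coefficients. The first two are
conjectured to agree. Theorem \ref{thmB} gives
$H_{\mathcal M/\mathfrak o}\subset H_{\mathcal M,f}$ for every $V$. The conjecture
therefore holds whenever $H_{\mathcal M/\mathfrak o}=H_{\mathcal M,nr}$. By
\cite{Sc2} Theorem 1.1 this is the case for products of at most $r$ curves.
\end{rem}

\begin{thebibliography}{AMMN}
\bibitem[AMMN]{AMMN} B. Antieau, A. Mathew, M. Morrow, T. Nikolaus, On the
Beilinson fiber square, Duke Math. J. 171 (2022).
\bibitem[Bei]{Bei} A. Beilinson, Height pairing between algebraic cycles, Contemp.
Math. 67 (1987).
\bibitem[Be]{Be} P. Berthelot, Finitude et puret\'e cohomologique en cohomologie
rigide, Invent. Math. 128 (1997).
\bibitem[BO]{BO} P. Berthelot, A. Ogus, Notes on Crystalline Cohomology, Princeton
Univ. Press, 1978.
\bibitem[Bh]{Bh} B. Bhatt, $p$-adic derived de Rham cohomology, arXiv:1204.6560.
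\bibitem[BL]{BL} B. Bhatt, J. Lurie, Absolute prismatic cohomology,
arXiv:2201.06120.
\bibitem[BM]{BM} B. Bhatt, A. Mathew, Syntomic complexes and $p$-adic \'etale Tate
twists, Forum Math. Pi 11 (2023).
\bibitem[BMS]{BMS} B. Bhatt, M. Morrow, P. Scholze, Topological Hochschild
homology and integral $p$-adic Hodge theory, Publ. Math. IH\'ES 129 (2019).
\bibitem[BS]{BS} B. Bhatt, P. Scholze, Prisms and prismatic cohomology, Ann. of
Math. 196 (2022).
\bibitem[BK]{BK} S. Bloch, K. Kato, $L$-functions and Tamagawa numbers of motives,
The Grothendieck Festschrift I, Birkh\"auser, 1990.
\bibitem[CN]{CN} P. Colmez, W. Nizio\l, Syntomic complexes and $p$-adic nearby
cycles, Invent. Math. 208 (2017).
\bibitem[dJ]{dJ} A. J. de Jong, Smoothness, semi-stability and alterations, Publ.
Math. IH\'ES 83 (1996).
\bibitem[De]{De} P. Deligne, La conjecture de Weil II, Publ. Math. IH\'ES 52
(1980).
\bibitem[FKM]{FKM} M. Flach, A. Krause, B. Morin, The de Rham and the syntomic
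logarithm.
\bibitem[FMo]{FMo} M. Flach, B. Morin, Weil-\'etale cohomology and zeta-values of
proper regular arithmetic schemes, Doc. Math. 23 (2018).
\bibitem[FM]{FM} J.-M. Fontaine, W. Messing, $p$-adic periods and $p$-adic \'etale
cohomology, Contemp. Math. 67 (1987).
\bibitem[Gi]{Gi} H. Gillet, Riemann--Roch theorems for higher algebraic
$K$-theory, Adv. Math. 40 (1981).
\bibitem[KM]{KM} N. Katz, W. Messing, Some consequences of the Riemann hypothesis
for varieties over finite fields, Invent. Math. 23 (1974).
\bibitem[Ne]{Ne} J. Nekov\'a\v r, $p$-adic Abel--Jacobi maps and $p$-adic heights,
CRM Proc. Lecture Notes 24 (2000).
\bibitem[NN]{NN} J. Nekov\'a\v r, W. Nizio\l, Syntomic cohomology and $p$-adic
regulators for varieties over $p$-adic fields, Algebra Number Theory 10 (2016).
\bibitem[Ni]{Ni} W. Nizio\l, On the image of $p$-adic regulators, Invent. Math.
127 (1997).
\bibitem[S1]{S1} K. Sato, $p$-adic \'etale Tate twists and arithmetic duality,
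Ann. Sci. \'Ec. Norm. Sup. 40 (2007).
\bibitem[S2]{S2} K. Sato, Cycle classes for $p$-adic \'etale Tate twists and the
image of $p$-adic regulators, Doc. Math. 18 (2013); numbering as in
arXiv:1004.1357.
\bibitem[S3]{S3} K. Sato, \'Etale cohomology of arithmetic schemes and zeta values
of arithmetic surfaces, J. Number Theory 227 (2021).
\bibitem[Sc1]{Sc1} A. J. Scholl, Integral elements in $K$-theory and products of
modular curves, NATO Sci. Ser. C 548 (2000).
\bibitem[Sc2]{Sc2} A. J. Scholl, Integral elements of $K$-theory and products of
modular curves II, arXiv:0710.5453.
\bibitem[Sz]{Sz} P. Scholze, $p$-adic Hodge theory for rigid-analytic varieties,
Forum Math. Pi 1 (2013); corrigendum, ibid. 4 (2016).
\bibitem[Tj]{Tj} T. Tsuji, $p$-adic \'etale cohomology and crystalline cohomology
in the semi-stable reduction case, Invent. Math. 137 (1999).
\bibitem[Tz]{Tz} N. Tsuzuki, Cohomological descent of rigid cohomology for proper
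coverings, Invent. Math. 151 (2003).
\bibitem[Wu]{Wu} Y.-T. Wu, On the $p$-adic local invariant cycle theorem,
arXiv:1511.08323.
\end{thebibliography}
\end{document}
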